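\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Minimizing maps with a prescribed singular set]{Energy minimizing harmonic maps with\\ a prescribed real-analytic singular set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a real-analytic submanifold of codimension $d\geq 3$ in Euclidean space, or in any real-analytic Riemannian manifold. If its normal bundle is trivial, we construct an energy minimizing map from a neighborhood of $\Gamma$ to the round sphere $S^{d-1}$ whose singular set is exactly $\Gamma$. Neither metric is perturbed. Thus a germ of a real-analytic submanifold is the singular set of an energy minimizing map if and only if its codimension is at least three.

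For $d\geq7$ we remove the hypothesis on the normal bundle by using a larger sphere. It follows that every closed manifold is diffeomorphic to the singular set of an energy minimizing map from a Euclidean domain to a round sphere.
\end{abstract}

\maketitle

\section{Introduction}

We ask which submanifolds are singular sets of energy minimizing harmonic maps when the metrics of the domain and target are given in advance. Our main result is the following. The first case of interest is a curve in Euclidean $\R^4$, with target $S^2$.

\medskip
\noindent\textbf{Theorem A.} \textit{Let $\Gamma$ be a real-analytic submanifold of codimension $d\geq3$, with trivial normal bundle, in a real-analytic Riemannian manifold $M$. Then there are an open neighborhood $\cO$ of $\Gamma$ and an energy minimizing map $u$ from $\cO$ to the round sphere $S^{d-1}$ such that $\sing u=\Gamma$.}
\medskip

Schoen and Uhlenbeck~\cite{SU} proved that the singular set of an energy minimizing map into a compact manifold has Hausdorff codimension at least three. Since normal bundles are locally trivial, Theorem A shows that there is no other local restriction on a real-analytic submanifold. In particular, a singular set need not be a minimal submanifold, or satisfy any other differential equation. For general normal bundles we prove:

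\medskip
\noindent\textbf{Theorem B.} \textit{Let $\Gamma$ be any real-analytic submanifold of codimension $d\geq3$ in a real-analytic Riemannian manifold $M$. Then there are an open neighborhood $\cO$ of $\Gamma$ and a stationary harmonic map $u$ from $\cO$ to a round sphere $S^{q-1}$ such that $\sing u=\Gamma$. If $d\geq7$, then $u$ is energy minimizing. If $M=\R^n$, one can take $q=n$.}
\medskip

Much more is known about restrictions on singular sets than about examples. The singular set of a minimizer is rectifiable, by Simon~\cite{Sim95} for real-analytic targets and by Naber and Valtorta~\cite{NV} in general. For maps from $B^4$ to $S^2$, Hardt and Lin~\cite{HL} showed that it locally consists of finitely many points and H\"older continuous curves; see Mi\'skiewicz~\cite{Mis} for higher dimensions. The basic example is $x/|x|$, which is minimizing by Brezis, Coron and Lieb~\cite{BCL} for $d=3$ and by Lin~\cite{Lin} for all $d\geq3$. Adding variables gives the case of Theorem A in which $\Gamma$ is an affine subspace of $\R^n$. To our knowledge, it was not known whether a given submanifold of $\R^n$ of positive dimension and without symmetry could be realized, even locally.

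Singularities have been prescribed in more flexible settings. Weakly harmonic maps can be discontinuous everywhere~\cite{Riv}. Hardt and Mou~\cite{HM} studied spaces of harmonic maps with a fixed singular set. Badran~\cite{Bad} prescribed singular sets of codimension two for circle-valued maps, which then have infinite energy. Jiang, Li and Yu~\cite{JLY} recently treated a prescription problem for stationary maps, in connection with the codimension three conjecture for that class. For minimal submanifolds, Simon~\cite{Sim23} and Liu~\cite{Liu} obtained very general singular sets by constructing a smooth ambient metric together with the solution. In Theorem A the metrics cannot be adjusted, and the map has to minimize energy.

Our approach adapts two ideas from Krummel's work~\cite{Krum} on minimal submanifolds with a common free boundary. The analogy is that the level sets of the map in Theorem A are sheets with common boundary $\Gamma$, whose conormals integrate to zero. The first idea, which \cite{Krum} takes from Kinderlehrer, Nirenberg and Spruck~\cite{KNS}, is the partial hodograph transformation: the solution itself is used as the coordinate transverse to $\Gamma$. We replace all $d$ normal coordinates by a scalar multiple $z$ of $u$. This flattens every sheet and turns $u$ into $z/|z|$. With the right scalar factor, the energy of each normal slice becomes Euclidean up to a relative error $O(|z|^2)$. A weighted stability inequality for $z/|z|$ absorbs this error and proves minimality.

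The second idea is the use of majorants in which different variables carry different weights, with products controlled by Vandermonde's identity \cite[Section 6]{Krum}. We construct $u$ as a power series in the distance $r$ to $\Gamma$, and the difficulty is convergence. For $d=3$, the equation for the coefficient of $r^j$ has eigenvalues $j(j+1)+2-\ell(\ell+1)$, $\ell\geq1$. Each step of the recursion loses two derivatives, and nothing is regained when $\ell=j$. We therefore filter series by a quantity $j-\ell$, which we call depth. We solve the nonlinear problem in closed form modulo terms of depth at least two, and find the remainder by a contraction argument in a majorant norm that weights depth separately from degree.

\medskip
\noindent\textbf{Organization of paper.} Section~\ref{sec:prelim} contains definitions and facts about Fermi coordinates. In Section~\ref{sec:results} we state an existence theorem and a minimality theorem, and derive Theorems A and B and some applications from them. Section~\ref{sec:min} proves the minimality theorem by the partial hodograph transformation. Sections~\ref{sec:approx} and~\ref{sec:conv}, which are independent of Section~\ref{sec:min}, prove the existence theorem.

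\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Throughout, $(M,g)$ is a Riemannian manifold of dimension $n=d+m$, where $d\geq3$, and $\Gamma\subset M$ is an embedded $m$-dimensional submanifold without boundary, not necessarily compact. We write $\nabla$ and $\Delta$ for the gradient and Laplacian of $g$, applied componentwise to vector-valued functions. The symbols $D_x$, $\Delta_x$, $\Delta_y$ denote Euclidean operators in coordinates, and $\nabla_S$, $\Delta_S$ denote the componentwise gradient and Laplacian of $S^{d-1}$. For $x\in\R^d$ we put $r=|x|$ and $\omega=x/r$. For $q\geq d$ we identify $\R^d$ with $\R^d\times\{0\}\subset\R^q$. Repeated indices are summed.

\subsection{Harmonic maps}
Let $\cO\subset M$ be open and $u\in W^{1,2}_{\rm loc}(\cO;S^{q-1})$. The map $u$ is \textit{energy minimizing} if $\int_{\cO}(|\nabla w|^2-|\nabla u|^2)\geq0$ for every $w\in W^{1,2}_{\rm loc}(\cO;S^{q-1})$ such that $w-u$ has compact support. It is \textit{weakly harmonic} if
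\begin{equation}\label{weak}
\int_{\cO}\langle\nabla u,\nabla v\rangle=\int_{\cO}|\nabla u|^2\,u\cdot v
\end{equation}
for all compactly supported $v\in W^{1,2}\cap L^\infty(\cO;\R^q)$. It is \textit{stationary} if, in addition, the tensor $\mathcal T=|\nabla u|^2g-2\,du\otimes du$ is divergence free in the sense of distributions. The set $\sing u$ is the complement in $\cO$ of the largest open set on which $u$ is smooth.

If $|w|=|u|=1$ and $v=w-u$, then $2u\cdot v=-|v|^2$. So for weakly harmonic $u$ and compactly supported $v$, \eqref{weak} gives
\begin{equation}\label{diff}
\int_{\cO}\big(|\nabla w|^2-|\nabla u|^2\big)=\int_{\cO}\big(|\nabla v|^2-|\nabla u|^2|v|^2\big).
\end{equation}

\subsection{Fermi coordinates}
For a sufficiently small continuous function $\delta:\Gamma\to(0,\infty)$, the exponential map is a diffeomorphism from the set of normal vectors of length less than $\delta$ onto a neighborhood $\cO_\delta$ of $\Gamma$. Local coordinates $y=(y_a)$ on $\Gamma$ and a local orthonormal normal frame $e_1,\dots,e_d$ give \textit{Fermi coordinates} $(x,y)\mapsto\exp_y(x_ie_i(y))$. They are real-analytic if the data are. Let
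\[
\D=x_i\partial_{x_i}=r\partial_r,\qquad\vartheta=\sqrt{\det g},\qquad b=D_x\log\vartheta,\qquad\beta=b\cdot x=\D\log\vartheta .
\]
The Gauss lemma for tubes \cite[Chapter 2]{Gray} says that $\nabla r^2=2\D$. Hence
\begin{equation}\label{gauss}
g^{ij}x_j=x_i,\qquad g^{aj}x_j=0,\qquad\Delta r^2=2(d+\beta),
\end{equation}
where $i,j$ refer to $x$ and $a$ refers to $y$. For $s>0$ the operator $\D+s$ is invertible on smooth functions, and on real-analytic functions, with
\[
(\D+s)^{-1}f(x,y)=\int_0^1t^{s-1}f(tx,y)\,dt .
\]
Let $\{T_A\}$ be the list of vector fields consisting of the $\partial_{y_a}$ and the rotations $x_k\partial_{x_i}-x_i\partial_{x_k}$. They annihilate $r$ and preserve the measure $dx\,dy$.

\begin{lemma}\label{fermi}
The inverse metric has the form $\partial_{x_i}\otimes\partial_{x_i}+c^{AB}\,T_A\otimes T_B$ with smooth coefficients $c^{AB}$, which are real-analytic if $g$ is real-analytic in the coordinates $(x,y)$. In particular $g^{ij}=\delta_{ij}+O(r^2)$ and $g^{ai}=O(r)$.
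\end{lemma}

\begin{proof}
Put $h^{ij}=g^{ij}-\delta_{ij}$ and $\partial_i=\partial_{x_i}$. Differentiating \eqref{gauss} gives $x_k\partial_ig^{ak}=-g^{ai}$ and $x_k\partial_ih^{kj}=-h^{ij}$. Differentiating again gives $x_kx_l\partial_{il}h^{kj}=-(\D-1)h^{ij}$ and $x_kx_l\partial_{ij}h^{kl}=2h^{ij}$. Therefore
\[
(\D+1)g^{ai}=x_kK^{a,ki},\qquad\D(\D+1)h^{ij}=x_kx_lK^{ki,lj},
\]
where
\[
K^{a,ki}=\partial_kg^{ai}-\partial_ig^{ak},\qquad
K^{ki,lj}=\partial_{kl}h^{ij}+\partial_{ij}h^{kl}-\partial_{il}h^{kj}-\partial_{kj}h^{il}.
\]
Since $h^{ij}(0,y)=0$, we conclude that
\begin{equation}\label{koszul}
g^{ai}=x_k(\D+2)^{-1}K^{a,ki},\qquad h^{ij}=x_kx_l(\D+2)^{-1}(\D+3)^{-1}K^{ki,lj}.
\end{equation}
The lemma follows because the functions $K$ are antisymmetric in $(k,i)$ and in $(l,j)$.
\end{proof}

Thus $\vartheta\Delta f=\partial_{x_i}(\vartheta\partial_{x_i}f)+T_A(\vartheta c^{AB}T_Bf)$. Expanding, and separating the Euclidean part, we write
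\begin{equation}\label{laplace}
\Delta=\Delta_x+\Delta_y+b\cdot D_x+p^{AB}T_AT_B+p^AT_A .
\end{equation}
All of $b,p^{AB},p^A$ vanish when the matrix $g$ is the identity. We also set
\[
a=a(y)=\frac{b(0,y)}{d-2}.
\]
Geometrically, $-(d-2)a$ is the mean curvature vector of $\Gamma$ in the frame $e_i$.

\subsection{Maps with a radial singularity along $\Gamma$}
A \textit{normal embedding} is a smooth map $\iota$ from the normal bundle of $\Gamma$ to some $\R^q$ which is linear and isometric on each fiber. It defines a function $\xi=\iota\circ\exp^{-1}:\cO_\delta\to\R^q$. In a small Fermi chart,
\[
\xi(x,y)=Q(y)x\quad\text{with }Q(y)\in O(q),
\]
and $Q$ can be taken real-analytic if the data are. When $q=d$, a normal embedding is the same thing as a global orthonormal normal frame, and in that frame $Q=I$.

A map on $\cO_\delta\setminus\Gamma$ is \textit{polar smooth} if, in each Fermi chart, it extends smoothly to $r=0$ as a function of $(r,\omega,y)$.

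\begin{lemma}\label{stationary}
Let $u:\cO_\delta\setminus\Gamma\to S^{q-1}$ be polar smooth and harmonic, with $u=Q(y)\omega$ at $r=0$. Then $u$ is a stationary harmonic map on $\cO_\delta$, $\sing u=\Gamma$, and
\begin{equation}\label{density}
|\nabla u|^2=|D_xu|^2+O(1)=(d-1)r^{-2}+O(r^{-1}).
\end{equation}
\end{lemma}

\begin{proof}
The functions $T_Au$ and $\partial_ru$ are locally bounded, so Lemma~\ref{fermi} gives \eqref{density}. Hence $u\in W^{1,2}_{\rm loc}(\cO_\delta)$. Cutting off a test function in $\{r<\rho\}$ produces an error that tends to zero with $\rho$, since $\rho^{-1}\int_{\{r<\rho\}}|\nabla u|=O(\rho^{d-2})$ locally. This proves \eqref{weak}.

The tensor $\mathcal T$ is divergence free on $\{r>0\}$. If $Y$ is a smooth vector field supported in a chart, with $x$-component $Y'$, then
\[
\int_{\{r>\rho\}}\langle\mathcal T,\nabla Y\rangle=-\int_{\{r=\rho\}}\mathcal T(\partial_r,Y),\qquad
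\mathcal T(\partial_r,Y)=\frac{d-1}{r^2}\,\omega\cdot Y'(0,y)+O(r^{-1}).
\]
Because $\int_{S^{d-1}}\omega=0$, the boundary integral is $O(\rho^{d-2})$. So $u$ is stationary. Finally, $u$ has no continuous representative near any point of $\Gamma$.
\end{proof}

\section{Statement of main results and applications}\label{sec:results}

\subsection{Main results}
Theorems A and B follow from the next two statements.

\begin{theorem}\label{exist}
Let $(M,g)$, $\Gamma$ and a normal embedding $\iota$ into $\R^q$ be real-analytic. Then for some $\delta$ there is a polar smooth harmonic map $u:\cO_\delta\setminus\Gamma\to S^{q-1}$ such that, in each Fermi chart,
\begin{equation}\label{expansion}
u=Q(y)\Big(\omega-\frac r2\big(a-(a\cdot\omega)\,\omega\big)\Big)+O(r^2).
\end{equation}
\end{theorem}

\begin{theorem}\label{minimal}
Let $(M,g)$, $\Gamma$ and $\iota$ be smooth, and let $u:\cO_{\delta_0}\setminus\Gamma\to S^{q-1}$ be a polar smooth harmonic map satisfying \eqref{expansion}. Suppose that $q=d$ or $d\geq7$. Then there is a positive continuous function $\delta\leq\delta_0$ such that
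\begin{equation}\label{strict}
\int_{\cO_\delta}\big(|\nabla w|^2-|\nabla u|^2\big)\geq\int_{\cO_\delta}|w-u|^2
\end{equation}
whenever $w\in W^{1,2}_{\rm loc}(\cO_\delta;S^{q-1})$ and $w-u$ has compact support.
\end{theorem}

\begin{proof}[Proof of Theorems A and B]
By Grauert's theorem~\cite{Grau}, $M$ has a real-analytic embedding in some $\R^{q}$; for $M=\R^n$ take the identity. Its differential identifies the normal bundle of $\Gamma$ with a real-analytic subbundle of $\Gamma\times\R^q$. The isometric factor in the polar decomposition of this identification is a real-analytic normal embedding.

If the normal bundle is trivial, regard a continuous frame as $d$ maps $\Gamma\to\R^q$. Approximate them in the fine $C^0$ topology by real-analytic maps, which is possible by \cite{Grau} and Whitney's approximation theorem. Projecting to the subbundle and orthonormalizing gives a real-analytic normal embedding into $\R^d$. In both cases we now apply Theorem~\ref{exist}, Lemma~\ref{stationary} and Theorem~\ref{minimal}.
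\end{proof}

\begin{remark}{\rm
By \eqref{strict}, $u$ is the only minimizer with its boundary values on each smooth domain compactly contained in $\cO_\delta$. The neighborhood cannot be chosen independently of $\Gamma$. For instance, every minimizer $u:B_1^n\to S^2$ satisfies $\mathcal H^{n-3}(\sing u\cap B_{1/2})\leq C(n)$; see \cite{NV,MMS}.
}\end{remark}

\begin{remark}{\rm
We do not decide whether a submanifold with nontrivial normal bundle and $3\leq d\leq6$ is globally the singular set of a minimizing map into some target. In that case we obtain a stationary map globally and minimizing maps locally.
}\end{remark}

\subsection{Applications}

\begin{corollary}
The following hold with the Euclidean metric on the domain.
\begin{enumerate}
\item[(i)] Every real-analytic embedded curve in $\R^4$, and every orientable real-analytic embedded surface in $\R^5$, is the singular set of an energy minimizing map from a neighborhood to $S^2$.
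\item[(ii)] Every closed smooth manifold is diffeomorphic to the singular set of an energy minimizing map from an open subset of a Euclidean space to a round sphere.
\item[(iii)] If $\Gamma_1,\dots,\Gamma_k\subset\R^n$ are real-analytic submanifolds through the origin, each of codimension at least three, then near the origin their union is the singular set of an energy minimizing map into a product of round spheres.
\end{enumerate}
\end{corollary}

\begin{proof}
In (i) the normal bundle is stably trivial and its rank exceeds the dimension of the base, so it is trivial and Theorem A applies. For (ii), embed the manifold as a real-analytic submanifold of codimension at least seven and use Theorem B. For (iii), Theorem A gives minimizers $u_1,\dots,u_k$ on a common ball about the origin. The energy of a map into a product is the sum of the energies of its components, so $(u_1,\dots,u_k)$ is minimizing.
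\end{proof}

\section{Minimality}\label{sec:min}

\subsection{Setup}
Let $u,w$ be as in Theorem~\ref{minimal}, with $\delta$ to be chosen, and let $v=w-u$. In this section, constants $C$ associated with $u$ or $g$ are independent of $w$ and $\delta$, and are locally bounded as functions of $y\in\Gamma$. Smallness conditions on $\delta(y)$ in terms of such constants can therefore be met by a positive continuous function. Put
\[
\widehat\vartheta(x,y)=\vartheta(x,y)/\vartheta(0,y)=1+(d-2)\,a\cdot x+O(r^2).
\]
By \eqref{diff} and Fubini's theorem, it suffices to show that for almost every $y$
\[
I(y):=\int_{\{|x|<\delta(y)\}}\big(|\nabla v|^2-|\nabla u|^2|v|^2-|v|^2\big)\,\widehat\vartheta\,dx\geq0 .
\]
Fix $y$ such that $v(\cdot,y)$ is a compactly supported $W^{1,2}$ function and $|w(\cdot,y)|=1$ almost everywhere, and write $\delta=\delta(y)$. Since $g^{ij}=\delta_{ij}+O(r^2)$ and $g^{ai}=O(r)$, completing the square in $D_yv$ gives $|\nabla v|^2\geq(1-Cr^2)|D_xv|^2$. With \eqref{density}, this yields
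\begin{equation}\label{slice}
I(y)\geq\int\Big((1-Cr^2)|D_xv|^2-(|D_xu|^2+C)|v|^2\Big)\widehat\vartheta\,dx .
\end{equation}

\subsection{Partial hodograph transformation}
Suppose that $q=d$, and use the frame in which $Q=I$. We keep $y$ and replace $x$ by
\[
z=\Psi(x)=\big(1+\tfrac12a\cdot x\big)\,|x|\,u(x,y),\qquad\Psi(0)=0 .
\]
By \eqref{expansion}, $\Psi(x)$ equals $x+(a\cdot x)x-\frac12|x|^2a$ plus $r^3$ times a polar smooth map. Hence $\Psi$ is $C^1$ and
\[
D\Psi=(1+a\cdot x)I+x\otimes a-a\otimes x+O(r^2).
\]
For small $\delta$, the map $\Psi$ is a $C^1$ diffeomorphism from $B_\delta$ onto an open subset of $B_{2\delta}$, and $|z|$ is comparable to $r$. The term $x\otimes a-a\otimes x$ is antisymmetric, so
\[
D\Psi\,D\Psi^{T}=(1+2a\cdot x)I+O(r^2),\qquad\det D\Psi=1+d\,(a\cdot x)+O(r^2).
\]
The first order terms now cancel against that of $\widehat\vartheta$:
\begin{equation}\label{cancel}
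\frac{\widehat\vartheta\;D\Psi\,D\Psi^{T}}{\det D\Psi}=I+O(|z|^2).
\end{equation}
By construction $u\circ\Psi^{-1}=z/|z|$. Let $\tilde v=v\circ\Psi^{-1}$, extended by zero, so that $z/|z|+\tilde v$ has unit length. Changing variables in \eqref{slice}, and using \eqref{cancel} for both $v$ and $u$, we obtain
\begin{equation}\label{slice2}
I(y)\geq\int_{\R^d}\Big(|D\tilde v|^2-\frac{d-1}{|z|^2}|\tilde v|^2\Big)dz-C\int_{\R^d}\big(|z|^2|D\tilde v|^2+|\tilde v|^2\big)\,dz .
\end{equation}

\subsection{A weighted stability inequality}
We need the first integral in \eqref{slice2} to control the second. Bousquet and Lamy~\cite{BL} recently proved a related estimate for $d=3$, modulo translations, among maps with one singularity. Our slices are arbitrary Sobolev maps, so we argue directly. The proof starts from the null Lagrangian of Lin~\cite{Lin}. It then uses a cubic vector field, in the spirit of the entropies of Jin and Kohn~\cite{JinKohn}.

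\begin{lemma}\label{stability}
Let $d\geq3$ and $w\in W^{1,2}_{\rm loc}(\R^d;S^{d-1})$. Suppose that $v=w-\omega$ vanishes outside $B_R$. Then
\[
\int_{\R^d}\big(r^2|Dv|^2+|v|^2\big)\,dx\leq C(d)\,R^2\int_{\R^d}\Big(|Dv|^2-\frac{d-1}{r^2}|v|^2\Big)dx .
\]
\end{lemma}

\begin{proof}
For vector fields $f,f'$ let $\mathcal N(f,f')=\dv f\,\dv f'-\operatorname{tr}(Df\,Df')$. For smooth fields, $\mathcal N(f,f')=\dv(f'\dv f-(Df)f')$. By approximation,
\begin{equation}\label{null}
\int\mathcal N(f,v)=0,\qquad\int r^2\mathcal N(f,v)=-2\int x\cdot\big(v\dv f-(Df)v\big)
\end{equation}
for every $f\in W^{1,2}_{\rm loc}$. Since the range of $Dw$ lies in $w^\perp$, we can write
\[
Dw=\frac{\dv w}{d-1}\,(I-w\otimes w)+\Sigma+\Omega+B\otimes w .
\]
Here $B=(Dw)w\in w^\perp$, and $\Sigma$ and $\Omega$ are endomorphisms of $w^\perp$, the first symmetric and trace free, the second antisymmetric. Then
\[
e:=|Dw|^2-\frac{\mathcal N(w,w)}{d-2}=\frac{d-1}{d-2}|\Sigma|^2+\frac{d-3}{d-2}|\Omega|^2+|B|^2\geq|\Sigma|^2+|B|^2 .
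\]
The corresponding expression for $\omega$ vanishes. Subtracting it gives
\begin{equation}\label{e}
e=|Dv|^2+2\langle D\omega,Dv\rangle-\frac{2\mathcal N(\omega,v)+\mathcal N(v,v)}{d-2}.
\end{equation}
By \eqref{null}, and \eqref{diff} for the map $\omega$,
\begin{equation}\label{deficit}
\int e=\int\Big(|Dv|^2-\frac{d-1}{r^2}|v|^2\Big).
\end{equation}

Next put $t=\omega\cdot w$ and $\zeta=\omega-tw\in w^\perp$, so that $|\zeta|^2=1-t^2\leq2(1-t)=|v|^2$. Consider the $W^{1,2}_{\rm loc}$ vector field
\[
\Phi=(d-1)\,t\,x-r(1-t^2)\,w .
\]
Using $Dt=r^{-1}(w-t\omega)+(Dw)^T\omega$, and writing $\phi(t)=(d^2-d+1)t-t^3$, we compute
\begin{align*}
\dv\Phi&=\phi(t)+r\big((d-1)\,\omega\cdot(Dw)\omega+2t\,\omega\cdot B-(1-t^2)\dv w\big)\\
&=\phi(t)+r\big((d-1)\,\zeta\cdot\Sigma\zeta+(d+1)\,t\,\zeta\cdot B\big).
\end{align*}
Outside $B_R$ we have $\Phi=(d-1)x$, whose divergence is $\phi(1)$. Hence $\int(\dv\Phi-\phi(1))=0$. Also $\phi'\geq4$ on $[-1,1]$, so $\phi(1)-\phi(t)\geq2|v|^2$. It follows that $2\int|v|^2\leq2d\int r|v|\sqrt e$, and thus
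\begin{equation}\label{L2}
\int|v|^2\leq d^2\int r^2e .
\end{equation}

Finally we multiply \eqref{e} by $r^2$ and integrate. We have $\dv(r^2D\omega)=-(d-1)\omega$ and $2\omega\cdot v=-|v|^2$. Together with \eqref{null}, these give
\begin{gather*}
2\int r^2\langle D\omega,Dv\rangle=-(d-1)\int|v|^2,\qquad\int r^2\mathcal N(\omega,v)=(d-1)\int|v|^2,\\
\Big|\int r^2\mathcal N(v,v)\Big|\leq C(d)\int r|v||Dv| .
\end{gather*}
By Young's inequality and \eqref{L2}, $\int r^2|Dv|^2\leq C(d)\int r^2e$. Since $e\geq0$ and $e=0$ outside $B_R$, the lemma follows from \eqref{deficit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minimal}]
If $q=d$, apply Lemma~\ref{stability} with $R=2\delta$ in \eqref{slice2}. For small $\delta$ this gives
\[
I(y)\geq\Big(\frac1{4C(d)\delta^2}-C\Big)\int_{\R^d}\big(|z|^2|D\tilde v|^2+|\tilde v|^2\big)\,dz\geq0 .
\]
If $d\geq7$ we use Hardy's inequality instead; this is the range in which the equator map is minimizing, by J\"ager and Kaul~\cite{JK}. From \eqref{slice} and \eqref{density},
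\[
I(y)\geq\Big((1-C\delta)\frac{(d-2)^2}{4}-(d-1)-C\delta\Big)\int\frac{|v|^2}{r^2}\,dx .
\]
This is nonnegative for small $\delta$, because $(d-2)^2>4(d-1)$.
\end{proof}

\section{An explicit approximate solution}\label{sec:approx}

From now on the data are real-analytic. We look for a map $u$ and a scalar function $\Lambda$ such that
\begin{equation}\label{system}
r^2\Delta u+\Lambda u=0,\qquad|u|^2=1 .
\end{equation}
A solution is a harmonic map to $S^{q-1}$ on $\{r>0\}$. Treating $\Lambda$ as an unknown has the advantage that the nonlinear terms contain no derivatives.

As in Hadamard's construction of fundamental solutions~\cite{Had}, we use odd powers of $r$ with real-analytic coefficients. Recall that $|\xi|=r$ and $\D\xi=\xi$. By Lemma~\ref{fermi}, $|\nabla\xi|^2=d+O(r^2)$. So near $\Gamma$ we may define real-analytic functions
\begin{equation}\label{mueta}
\mu=\Big(\frac{d-2+\beta}{|\nabla\xi|^2-2}\Big)^{1/2},\qquad
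\eta=-\frac1{2\mu\vartheta}\,(\D+d-1)^{-1}\big(\mu\vartheta\,\Delta(\mu\xi)\big),
\end{equation}
and set
\[
u_0=\frac{\mu\xi}{r}+r\eta,\qquad\Lambda_0=d-1+\beta+2\,\frac{\D\mu}{\mu}.
\]
A change of Fermi chart multiplies $\vartheta$ by a function of $y$ alone. Thus $u_0$ and $\Lambda_0$ are defined on a whole neighborhood of $\Gamma$. They are unchanged if $g$ is multiplied by a constant and $\iota$ is rescaled accordingly.

\begin{lemma}\label{approx}
The map $u_0$ has the expansion \eqref{expansion}, and
\begin{equation}\label{errors}
r^2\Delta u_0+\Lambda_0u_0=r^3\Delta\eta,\qquad|u_0|^2-1=r^2\chi,
\end{equation}
where $\chi=|\eta|^2-\vartheta^{-1}(\D+d)^{-1}(\vartheta\mu\Delta\mu)$ is real-analytic.
\end{lemma}

\begin{proof}
By \eqref{gauss}, every function $G$ satisfies
\begin{gather*}
r^3\Delta(G/r)=r^2\Delta G-2\D G+(3-d-\beta)G,\\
\Delta(r^2G)=r^2\Delta G+4\D G+2(d+\beta)G .
\end{gather*}
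Take $G=\mu\xi+r^2\eta$ in the first identity. The operator $-2\D+2+2\D\mu/\mu$ annihilates $\mu\xi$, so
\begin{align*}
r(r^2\Delta u_0+\Lambda_0u_0)&=r^2\Delta G-2\D G+(2+2\D\mu/\mu)G\\
&=r^2\Big(\Delta(\mu\xi)+2\D\eta+2\big(d-1+\beta+\D\mu/\mu\big)\eta\Big)+r^4\Delta\eta .
\end{align*}
The large bracket equals $\Delta(\mu\xi)+2(\mu\vartheta)^{-1}(\D+d-1)(\mu\vartheta\eta)$, which is zero. This is the first identity in \eqref{errors}.

For the second, note that
\[
\xi\cdot\Delta(\mu\xi)=r^2\Delta\mu+2\D\mu+\mu\,(d+\beta-|\nabla\xi|^2).
\]
Taking the inner product of $2(\D+d-1)(\mu\vartheta\eta)=-\mu\vartheta\Delta(\mu\xi)$ with $\xi$, we get
\[
(\D+d-2)(2\mu\vartheta\,\xi\cdot\eta)=-\vartheta\Big(r^2\mu\Delta\mu+\D(\mu^2)+\mu^2(d+\beta-|\nabla\xi|^2)\Big).
\]
On the other hand,
\[
(\D+d-2)\big(\vartheta(\mu^2-1)\big)=\vartheta\Big(\D(\mu^2)+(d-2+\beta)(\mu^2-1)\Big).
\]
Add these equations. The terms $\D(\mu^2)$ cancel, and the choice of $\mu$ leaves
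\[
(\D+d-2)\big(\vartheta(\mu^2+2\mu\,\xi\cdot\eta-1)\big)=-r^2\vartheta\mu\Delta\mu .
\]
Since $(\D+d-2)^{-1}(r^2f)=r^2(\D+d)^{-1}f$ and $|u_0|^2=\mu^2+2\mu\,\xi\cdot\eta+r^2|\eta|^2$, the second identity follows.

Finally, $\mu=1+\frac12a\cdot x+O(r^2)$. At $x=0$, \eqref{laplace} gives $\Delta\xi=(d-2)Qa$, so $\Delta(\mu\xi)=(d-1)Qa$ and $\eta=-\frac12Qa$. This is \eqref{expansion}.
\end{proof}

What matters in \eqref{errors} is that $\Delta\eta$ and $\chi$ are real-analytic in the Cartesian variables $(x,y)$. This says much more than that the errors vanish to a certain order in $r$, as we now make precise.

\section{Convergence by majorants}\label{sec:conv}

\subsection{A filtration of functions on the sphere}
Let $V$ be one of the spaces $\R$, $\R^d$, $\R^q$, $\mathfrak{so}(q)$, $\R^q\otimes\R^d$, with the natural orthogonal action of $SO(d)\subset SO(q)$. The group acts on $C^\infty(S^{d-1};V)$ by $(R\cdot f)(\omega)=R\,[f(R^{-1}\omega)]$. By a \textit{product} $ff'$ we mean the pointwise application of an equivariant bilinear map between such spaces. Only finitely many products are used. In this section $C$ depends only on $d$ and $q$.

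Call $A\in\mathfrak{so}(d)$ \textit{planar} if $A=e\otimes e'-e'\otimes e$ for an orthonormal pair $e,e'$. For $\ell\geq0$ let $F_\ell$ be the space of $f\in C^\infty(S^{d-1};V)$ such that, for every planar $A$, the curve $t\mapsto e^{tA}\cdot f$ is a trigonometric polynomial of degree at most $\ell$. The space $F_\ell$ is $SO(d)$-invariant, it is preserved by equivariant linear maps, and $F_\ell F_{\ell'}\subset F_{\ell+\ell'}$. Note that the $\R^q$-valued function $\omega$ belongs to $F_0$.

Constant functions belong to $F_\tau$, where $\tau=0$ for $V=\R$, $\tau=2$ for $V=\R^q\otimes\R^d$, and $\tau=1$ otherwise. For $\mathfrak{so}(q)=\bigwedge^2\R^q$ this holds because the nonzero eigenvalues $\pm i$ of a planar $A$ are simple.

Let $E_\ell$ be the $L^2$-orthogonal complement of $F_{\ell-1}$ in $F_\ell$, with $F_{-1}=0$. For $f\in E_\ell$ put $|f|_*=(1+\ell)^d\|f\|_{L^2}$.

\begin{lemma}\label{spin}
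The spaces $F_\ell=E_0\oplus\dots\oplus E_\ell$ are finite dimensional, and the following hold.
\begin{enumerate}
\item[(i)] Each component of $f\in E_\ell$ is a sum of spherical harmonics of degrees $p$ with $|p-\ell|\leq\tau$.
\item[(ii)] Equivariant linear differential operators map $E_\ell$ to $E_\ell$.
\item[(iii)] For planar $A$, the operator $J_Af=\frac{d}{dt}\big|_{t=0}\,e^{tA}\cdot f$ preserves $E_\ell$ and has $L^2$ operator norm at most $\ell$ there.
\item[(iv)] If $f\in E_\ell$ and $f'\in E_{\ell'}$, then the components $(ff')_{\ell''}\in E_{\ell''}$ of their product satisfy $\sum_{\ell''}|(ff')_{\ell''}|_*\leq C|f|_*|f'|_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $H_p$ of spherical harmonics of degree $p$ lies in $F_p$. It is irreducible and contains $\operatorname{Re}(\omega_1+i\omega_2)^p\notin F_{p-1}$, so $H_p\cap F_{p-1}=0$. The projection onto $H_p$ is equivariant. Hence $F_\ell=H_0\oplus\dots\oplus H_\ell$ when $V=\R$.

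For general $V$, $f\in F_\ell$ and a constant $e\in V$, the scalar function $f\cdot e$ lies in $F_{\ell+\tau}$. This gives finite dimensionality and the upper bound in (i). If $Y\in H_p$ and $p+\tau<\ell$, then $Ye\in F_{\ell-1}$ is orthogonal to $E_\ell$. This gives the lower bound.

Part (ii) holds because the operator preserves $F_\ell$ and its adjoint preserves $F_{\ell-1}$. In (iii), $E_\ell$ is an invariant subspace on which $J_A$ is skew-adjoint, with eigenvalues $ip$, $|p|\leq\ell$.

For (iv), assume $\ell'\leq\ell$. If $h\in F_{\ell''}$, the $L^2$ inner product of $ff'$ with $h$ is the inner product of $f$ with a product of $f'$ and $h$. It vanishes if $\ell'+\ell''<\ell$. So only the indices with $|\ell''-\ell|\leq\ell'$ occur. By (i) and the standard bound for spherical harmonics, $\|f'\|_{L^\infty}\leq C(1+\ell')^{(d-2)/2}\|f'\|_{L^2}$. Thus the sum is at most
\[
(1+2\ell)^d(1+2\ell')^{1/2}\|f\|_{L^2}\|f'\|_{L^\infty}\leq C|f|_*|f'|_* .\qedhere
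\]
\end{proof}

\subsection{Majorant norms}
We consider formal series
\begin{equation}\label{series}
f=\sum_{j\geq0}\ \sum_{\gamma\in\mathbb N_0^m}\ \sum_{\ell=0}^{j}r^jy^\gamma f_{j\gamma\ell}(\omega),\qquad f_{j\gamma\ell}\in E_\ell .
\end{equation}
The term with index $(j,\gamma,\ell)$ has \textit{degree} $\nu=j+|\gamma|$ and \textit{depth} $k=j-\ell\geq0$. For a parameter $\varepsilon\in(0,\frac12]$, let
\[
W(\nu,k)=\varepsilon^k\binom{\nu+k}{k}^{-1}.
\]
This weight is nonincreasing in $\nu$, and
\begin{equation}\label{weights}
W(\nu+\nu',k+k')\leq W(\nu,k)\,W(\nu',k'),\qquad W(\nu,k+1)=\frac{\varepsilon(k+1)}{\nu+k+1}\,W(\nu,k).
\end{equation}
The inequality holds because $\binom{\nu+k}{k}\binom{\nu'+k'}{k'}$ is one term in Vandermonde's sum for $\binom{\nu+\nu'+k+k'}{k+k'}$. Banach algebras with weights of this type are classical for the Cauchy and Goursat problems; see Wagschal~\cite{Wag}.

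For $s=0,1,2$ let $\X_s$ be the Banach space of series \eqref{series} with finite norm
\[
\|f\|_s=\sum_{j,\gamma,\ell}\sigma_s\,W(\nu,k)\,|f_{j\gamma\ell}|_*,\qquad\sigma_0=1,\quad\sigma_1=1+k,\quad\sigma_2=(1+k)(1+j).
\]
Let $\X_s^+$ be the closed subspace of series all of whose terms have depth at least two. For example, $r^2\in\X_2^+$.

Since $k\leq\nu$, we have $W(\nu,k)\geq(\varepsilon/4)^\nu$. By Lemma~\ref{spin}(i), any fixed $C^p$ norm on $E_\ell$ is bounded by a power of $1+\ell$ times the $L^2$ norm, up to a constant. So a series in $\X_0$ converges, with all derivatives in $(r,\omega,y)$, locally uniformly for $|r|,|y_a|<\varepsilon/4$. In that region the formal operations below agree with the usual ones.

\begin{lemma}\label{ops}
The following hold with $C$ independent of $\varepsilon$.
\begin{enumerate}
\item[(i)] $\|ff'\|_s\leq C\|f\|_s\|f'\|_s$, and $ff'\in\X_s^+$ if one factor is in $\X_s^+$.
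\item[(ii)] If a $V$-valued function $f(x,y)$ extends holomorphically to the polydisc of radius $2$ in $\mathbb C^n$, with $|f|\leq K$ there, then $\|r^\tau f\|_2\leq2^mCK$.
\item[(iii)] If $T=\partial_{y_a}$, or $T=J_A$ with $A$ planar, then
\[
\|rTf\|_0\leq\varepsilon\|f\|_1,\qquad\|rTf\|_1\leq2\varepsilon\|f\|_2 .
\]
\item[(iv)] For $\R^q$-valued $f$, we have $\|rD_xf\|_0+\|r^2\Delta_xf\|_0\leq C\|f\|_2$.
\end{enumerate}
The operators in (iii) and (iv) do not decrease depth.
\end{lemma}

\begin{proof}
(i) The product of terms with parameters $(j,\nu,k)$ and $(j',\nu',k')$ is a sum of terms with parameters $(j+j',\nu+\nu',k+k'+i)$, where $i\geq0$. By \eqref{weights}, the weight $W$ of such a term is at most $2^{-i}W(\nu,k)W(\nu',k')$. Its factor $\sigma_s$ is at most $1+i$ times the product of the two original factors. Since $(1+i)2^{-i}\leq1$, Lemma~\ref{spin}(iv) gives the claim.

(ii) For a unit vector $e\in V$, we have $r^\tau x^\alpha y^\gamma e=r^{|\alpha|+\tau}y^\gamma\,\omega^\alpha e$ with $\omega^\alpha e\in F_{|\alpha|+\tau}$. This has the form \eqref{series}, and its norm is at most $C(1+|\alpha|)^{d+3}$ because $W\leq1$. Now sum the Taylor series of $f$, whose coefficients are bounded by $2^{-|\alpha|-|\gamma|}K$.

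(iii) The operator $rT$ preserves $\ell$, raises $j$ and $k$ by one, and does not lower $\nu$. It multiplies the norm of a coefficient by at most $\nu$; for $J_A$ we use Lemma~\ref{spin}(iii). By \eqref{weights}, $\nu W(\nu,k+1)\leq\varepsilon(k+1)W(\nu,k)$. This gives the first bound, and the second follows from $k+2\leq2(1+j)$.

(iv) For $h=h(\omega)\in E_\ell$,
\[
rD_x(r^jh)=r^j(j\,h\otimes\omega+\nabla_Sh),\qquad r^2\Delta_x(r^jh)=r^j\big(j(j+d-2)+\Delta_S\big)h .
\]
By Lemma~\ref{spin}(ii), both operators preserve $(j,\gamma,\ell)$. By Lemma~\ref{spin}(i), the first has norm at most $C(1+j)$, and the second is self-adjoint with eigenvalues among
\begin{equation}\label{eigen}
(j-p)(j+p+d-2),\qquad p\geq0,\quad|p-\ell|\leq1 .
\end{equation}
These are at most $C\sigma_2$ in absolute value.
\end{proof}

\subsection{The linearized system}
In the Euclidean case, the linearization of \eqref{system} at $(u,\Lambda)=(\omega,d-1)$ is
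\[
\mathcal L(v,\lambda)=\big(r^2\Delta_xv+(d-1)v+\lambda\omega,\ \ 2\,\omega\cdot v\big),
\]
where $v$ is $\R^q$-valued and $\lambda$ is scalar. By Lemma~\ref{spin}(ii), $\mathcal L$ acts separately on each index $(j,\gamma,\ell)$.

\begin{lemma}\label{inverse}
The operator $\mathcal L$ is bijective on each index with $j-\ell\geq2$. It is an isomorphism $\X_2^+\times\X_0^+\to\X_0^+\times\X_2^+$, and $\|\mathcal L^{-1}\|\leq C_1$ with $C_1$ independent of $\varepsilon$.
\end{lemma}

\begin{proof}
Fix an index with $k\geq2$, and let $L=j(j+d-2)+d-1+\Delta_S$ on $E_\ell$. The numbers \eqref{eigen} are at least $(k-1)(j+1)$. Thus $\sigma_2/3\leq L\leq C\sigma_2$ as self-adjoint operators.

The pointwise projection $P=I-\omega\otimes\omega$ preserves $E_\ell$ and is an orthogonal projection there. So $PLP\geq\sigma_2/3$ on $PE_\ell$. The equation $\mathcal L(v,\lambda)=(f,h)$ is equivalent to
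\[
v=Pv+\tfrac12h\omega,\qquad PLPv=P\big(f-\tfrac12L(h\omega)\big),\qquad\lambda=\omega\cdot(f-Lv).
\]
It therefore has a unique solution, and
\[
\sigma_2\|v\|_{L^2}+\|\lambda\|_{L^2}\leq C\big(\|f\|_{L^2}+\sigma_2\|h\|_{L^2}\big).
\]
Multiply by $(1+\ell)^dW(\nu,k)$ and sum over all indices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Fix $\varepsilon\in(0,\frac12]$ with $2m\varepsilon^2C_1\leq\frac14$.

\emph{Step 1: rescaling.} Take a real-analytic Fermi chart centered at a given point of $\Gamma$, with $g(0)=I$. For small $\rho>0$ replace $g(x,y)$ and $Q(y)$ by $g(\rho x,\rho y)$ and $Q(\rho y)$. This amounts to multiplying the metric by $\rho^{-2}$, which does not affect \eqref{system}. As $\rho\to0$, the holomorphic extensions of these functions converge to $I$ and $Q(0)$, uniformly on the polydisc of radius $3$. Put $\mathcal A_a=Q^{-1}\partial_{y_a}Q\in\mathfrak{so}(q)$. By \eqref{koszul}, \eqref{mueta} and Cauchy's estimates, the functions
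\[
b,\quad p^{AB},\quad p^A,\quad\mathcal A_a,\quad\mu-1,\quad\Lambda_0-(d-1),\quad Q^{-1}\eta,\quad Q^{-1}\Delta\eta,\quad\chi
\]
tend to zero uniformly on the polydisc of radius $2$. By Lemma~\ref{ops}(ii), the scalar functions in this list, and $r$ times the others, tend to zero in $\X_2$. In particular
\[
U:=Q^{-1}u_0-\omega=(\mu-1)\omega+rQ^{-1}\eta\longrightarrow0\quad\text{in }\X_2 .
\]
Since $r^2\in\X_2^+$, we also have
\[
\mathcal R:=\big(r^3Q^{-1}\Delta\eta,\ r^2\chi\big)\longrightarrow0\quad\text{in }\X_0^+\times\X_2^+ .
\]

\emph{Step 2: the Laplacian.} The operator $\widetilde\Delta=Q^{-1}\Delta Q$ is obtained from \eqref{laplace} by replacing $\partial_{y_a}$ with $\partial_{y_a}+\mathcal A_a$. Let $\widetilde T_A$ be the resulting first order operators. Each rotation field has the form $(A'x)\cdot D_x$ with $A'$ planar, and it acts on $\R^q$-valued functions as $A'-J_{A'}$. Moreover $rA'\in\X_2$. By Lemma~\ref{ops}, every $r\widetilde T_A$ is therefore bounded from $\X_2^+$ to $\X_1^+$ and from $\X_1^+$ to $\X_0^+$, uniformly as $\rho\to0$. Since $\widetilde T_A$ commutes with multiplication by $r$,
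\begin{align*}
r^2(\widetilde\Delta-\Delta_x)v={}&\sum_{a=1}^m(r\partial_{y_a}+r\mathcal A_a)^2v+(rD_xv)(rb)\\
&+p^{AB}(r\widetilde T_A)(r\widetilde T_B)v+rp^A(r\widetilde T_A)v .
\end{align*}
By Step 1 and Lemma~\ref{ops}, this operator maps $\X_2^+$ to $\X_0^+$ with norm at most $2m\varepsilon^2+o(1)$ as $\rho\to0$.

\emph{Step 3: the local solution.} Put $u=u_0+Qv$ and $\Lambda=\Lambda_0+\lambda$. By Lemma~\ref{approx}, the system \eqref{system} is equivalent to
\begin{equation}\label{fixed}
\mathcal L(v,\lambda)=-\mathcal R-\mathcal K(v,\lambda)-(\lambda v,\ |v|^2),
\end{equation}
where
\[
\mathcal K(v,\lambda)=\Big(r^2(\widetilde\Delta-\Delta_x)v+(\Lambda_0-d+1)v+\lambda U,\ \ 2U\cdot v\Big).
\]
By Steps 1 and 2, $\mathcal L^{-1}\mathcal K$ has norm at most $\frac12$ on $\X_2^+\times\X_0^+$ when $\rho$ is small. By Lemma~\ref{ops}(i), the last term of \eqref{fixed} is a bounded quadratic map from $\X_2^+\times\X_0^+$ to $\X_0^+\times\X_2^+$, and it does not depend on $\rho$. Also $\mathcal R\to0$. So for small $\rho$ the contraction mapping theorem gives a solution $(v,\lambda)\in\X_2^+\times\X_0^+$.

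Returning to the original scale, we have a polar smooth solution of \eqref{system} on a tube over a neighborhood of the given point. It is given by convergent series
\begin{equation}\label{form}
u=u_0+Q\sum_{j\geq2}r^jv_j(y,\omega),\qquad\Lambda=\Lambda_0+\sum_{j\geq2}r^j\lambda_j(y,\omega),
\end{equation}
with $v_j(y,\cdot)$ and $\lambda_j(y,\cdot)$ in $F_{j-2}$.

\emph{Step 4: patching.} At each point of $\Gamma$, a change of the frame and of $Q$ acts on $v_j$ and $\lambda_j$ by an element of $O(d)\times O(q-d)$. This conjugates planar rotations to planar rotations, so it preserves $F_{j-2}$. Hence, near any point of $\Gamma$ where two local solutions are defined, both have the form \eqref{form} in the same chart.

Suppose their coefficients are not all identical there, and let $j$ be the least index at which they differ. Subtract the two equations \eqref{fixed}. The operator $\mathcal K$ raises the order of vanishing in $r$, and $v$ and $\lambda$ vanish at $r=0$. So the difference of the terms $r^j(v_j,\lambda_j)$ lies in the kernel of $\mathcal L$ for each $y$. It is zero by Lemma~\ref{inverse}, a contradiction.

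The local solutions therefore agree on overlaps, and they define a polar smooth harmonic map on some $\cO_\delta\setminus\Gamma$. It satisfies \eqref{expansion} by \eqref{form} and Lemma~\ref{approx}.
\end{proof}

\end{document}
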